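# Exponential mixing for random Boussinesq equations: active scalar and zero diffusivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the two-dimensional Boussinesq equations on the torus, with viscosity but no thermal diffusion, driven by a white noise on as few as four Fourier modes of the velocity. We prove that every bounded initial temperature, of any size, is mixed exponentially fast, and that the law of the solution converges exponentially to a unique stationary measure. The rate is uniform in the diffusivity $\kappa\ge0$. For $\kappa=0$ it follows that the temperature gradient grows exactly exponentially, almost surely.

The proof reduces the dynamics to an exponentially attracting set on which mixing is known, as Liu, Wei, Xiang, Zhang and Zhao did for wave equations. Here the non-smoothing component has no damping, and the attraction has to come from the stirring itself.

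## 1. Introduction

A passive scalar carried by a randomly forced two-dimensional fluid is mixed exponentially fast [4, 10]. Temperature and salinity are not passive, since they drive the flow through buoyancy. This leads to the following question.

*Does a random flow still mix a scalar that acts back on it?*

We give an affirmative answer for the Boussinesq equations, with no smallness assumption on the scalar and no diffusion (Theorem B). The proof rests on a criterion for exponential attraction (Theorem A). Its verification involves three topics:

1. energy estimates that are uniform over all temperatures with a given $L^\infty$ bound;
2. contraction of a negative Sobolev norm of the scalar, which is stable under the feedback;
3. approximate controllability of the coupled system by finitely many modes.

### 1.1. Probabilistic framework

#### 1.1.1. Historical background

Hairer and Mattingly [14, 15] proved unique ergodicity and exponential mixing for the 2D Navier–Stokes equations with highly degenerate noise. Földes, Glatt-Holtz, Richards and Thomann [12] extended this theory to the Boussinesq equations with positive viscosity and diffusivity. These results use parabolic smoothing in every unknown.

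Liu, Wei, Xiang, Zhang and Zhao [22] showed how to dispense with smoothing. They assume that all trajectories approach a compact set exponentially fast, prove mixing on that set, and transfer the result to the whole space. Their application is a locally damped wave equation. Later work treats the Schrödinger and KdV equations [7, 8] and white-forced waves [21]. The 2D Euler equations with large damping are treated in [2]. In all these problems a damping term acts on the component that is not smoothed.

#### 1.1.2. The obstruction for active scalars, and an idea from wave equations

A non-diffusive temperature is neither smoothed nor damped. Its distribution function is conserved, so it can relax only weakly. The natural attracting set is $\{\theta=0\}$, where the equations reduce to Navier–Stokes.

This set does not attract pathwise, as the criterion of [22] would require. Without noise, $u=(0,\sin x_1)$, $\theta=\nu\sin x_1$ is a steady state of (1.1) below with $\kappa=0$. We therefore keep the reduction of [22], but prove attraction in probability. Two devices in our argument have counterparts in that paper: a functional that decreases only along discrete times, and separate treatments of high and low frequencies.

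#### 1.1.3. A general criterion

Let $(z_n)$ be a Markov chain, and let $\mathcal E,F$ be nonnegative measurable functions on its state space. One should think of $\mathcal E$ as an energy and of $F$ as a weighted distance to an invariant set.

**(H)** *There are $a,\delta,p\in(0,1)$, $K\ge1$ and an integer $T\ge2$ with the following properties.*

- *(a) (Growth) For all $z$ and $n\ge1$, one has $\mathbb E_z\mathcal E(z_n)\le a\mathcal E(z)+K$ and $\mathbb E_zF(z_1)\le KF(z)$.*
- *(b) (Discrete monotonicity) If $F(z)\le\delta$, then $\mathbb E_zF(z_{n(z)})\le F(z)/2$ for some $n(z)\in\{1,\dots,T\}$ depending measurably on $z$.*
- *(c) (Irreducibility) If $\mathcal E(z)\le 2K/(1-a)$, then $\mathbb P_z(F(z_2)\le\delta/2)\ge p$.*

**Theorem A.** *Under* (H) *there are $C,\gamma>0$, depending only on $a,\delta,p,K,T$, such that*
$$\mathbb E_z\min\{1,F(z_n)\}\le C(1+\mathcal E(z))^{1/2}e^{-\gamma n}\qquad\text{for all }z\text{ and }n\ge0 .$$

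The proof is a variant of the weak Harris argument of Hairer, Mattingly and Scheutzow [16]. The real work is to verify (b) and (c).

### 1.2. Random Boussinesq equations

On $\mathbb T^2=\mathbb R^2/(2\pi\mathbb Z)^2$ we consider
$$
\begin{cases}
\partial_tu+u\cdot\nabla u+\nabla \pi=\nu\Delta u+\theta\,\mathbf g+\partial_tW,\qquad \operatorname{div}u=0,\\
\partial_t\theta+u\cdot\nabla\theta=\kappa\Delta\theta,
\end{cases}\tag{1.1}
$$
where $\nu>0$, $\kappa\ge0$ and $\mathbf g=(0,1)$. All functions have zero mean.

We write $\|\cdot\|$ for the $L^2$ norm, $\Lambda=(-\Delta)^{1/2}$, and $\|f\|_\sigma=\|\Lambda^\sigma f\|$. The vorticity is $w=\operatorname{curl}u$, so that $\|w\|=\|\nabla u\|$. Let $\mathbf H^1$ be the space of divergence-free $H^1$ fields, and set
$$\mathcal B_M=\{\theta:\|\theta\|_{L^\infty}\le M\},\qquad \mathcal X_M=\mathbf H^1\times\mathcal B_M,\qquad \mathcal X=\bigcup_M\mathcal X_M .$$
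We use the metric $d(z,z')=\|u-u'\|+\|\theta-\theta'\|_{-1}$ for $z=(u,\theta)$ and $z'=(u',\theta')$. The associated dual-Lipschitz distance is $\|\cdot\|_L^*$, and $\mathscr D(\cdot)$ denotes the law of a random variable.

#### 1.2.1. Main result

For $k\in\mathbb Z^2\setminus\{0\}$, put $e_k=|k|^{-2}k^\perp\sin(k\cdot x)$ if the first nonzero coordinate of $k$ is positive, and $e_k=|k|^{-2}k^\perp\cos(k\cdot x)$ otherwise.

**(S)** *The noise is $W=\sum_{k\in\mathcal Z}q_k\beta_k(t)e_k$, where $q_k\ne0$ and the $\beta_k$ are independent Brownian motions. The set $\mathcal Z$ is finite and symmetric, generates the group $\mathbb Z^2$, and contains two vectors of different lengths.*

An example is $\mathcal Z=\{\pm(1,0),\pm(1,1)\}$. Under (S), the Navier–Stokes equations, that is (1.1) with $\theta=0$, have a unique stationary measure $\mu$ [14].

**Theorem B.** *Assume* (S). *For every $M>0$ there are $C,\gamma>0$ such that, for all $\kappa\ge0$, $(u_0,\theta_0)\in\mathcal X_M$ and $t\ge0$,*
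$$\mathbb E\sup_{r\ge t}\|\theta_r\|_{-1}\le C(1+\|\nabla u_0\|)e^{-\gamma t},\tag{1.2}$$
$$\|\mathscr D(u_t,\theta_t)-\mu\otimes\delta_0\|_L^*\le C(1+\|\nabla u_0\|)e^{-\gamma t}.\tag{1.3}$$
*In particular, $\mu\otimes\delta_0$ is the only stationary measure of* (1.1) *on $\mathcal X$.*

**Corollary 1.1.** *In the setting of Theorem B, there is a random variable $D$, with $\mathbb ED\le C(1+\|\nabla u_0\|)$, such that the following hold almost surely.*

1. *For all $t\ge0$, $\|\theta_t\|_{-1}\le De^{-\gamma t/2}$.*
2. *If $\kappa=0$ and $\theta_0\in H^1$ is not zero, then*
$$\frac\gamma2\le\liminf_{t\to\infty}\frac{\log\|\nabla\theta_t\|}t\le\limsup_{t\to\infty}\frac{\log\|\nabla\theta_t\|}t\le C .$$
3. *If $\kappa>0$, then $\|\theta_t\|\le C\kappa^{-1/2}De^{-\gamma t/2}$ for $t\ge1$.*

#### 1.2.2. Discussion of the result

**Passive and active scalars.** The closest results are those of Bedrossian, Blumenthal and Punshon-Smith [3, 4, 5] and of Cooperman and Rowan [10]. They concern (1.1) without the term $\theta\mathbf g$. In that case the velocity is a Markov process, and mixing follows from the ergodicity of the motion of two particles. With buoyancy the velocity depends on the whole scalar field, and there is no closed two-particle process.

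To our knowledge, Theorem B is the first exponential mixing result for a non-diffusive active scalar in a randomly forced Navier–Stokes fluid. It is also, to our knowledge, the first to identify the stationary measures of (1.1) for $\kappa=0$.

**Zero diffusivity.** For $\kappa=0$, global regularity is classical [6, 17], but the long-time dynamics is poorly understood. Without noise, the known upper bounds on $\|\nabla\theta_t\|$ are of exponential type [20], while Kiselev, Park and Yao [18] construct solutions with at least algebraic growth. With noise, Corollary 1.1 shows that growth is exponential for every nonzero datum. Since $\|\theta_t\|$ is conserved, the weak norm in Theorem B cannot be replaced by the $L^2$ norm.

**Small diffusivity.** For $\kappa>0$, diffusion alone gives decay on the time scale $1/\kappa$. Corollary 1.1 reduces this to $|\log\kappa|$.

**Limitations.** The rate is not explicit, and we allow it to depend on $M$. We do not treat boundaries or the unforced problem. The facts about the passive system that we use are quoted in Theorem 4.1 and are not reproved.

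### 1.3. Overview of the proof

#### 1.3.1. Contraction for the passive scalar

Let $U_t$ be the transport operator of the Navier–Stokes flow. For a small $s>0$ we prove
$$\mathbb E\|U_tf\|_{-s}^2\le Ce^{-\gamma t}\|f\|_{-s}^2 .$$
The same norm appears on both sides. The usual mixing bound, from $H^1$ to $H^{-1}$, cannot be iterated and would not suffice.

High frequencies contract because trajectories separate, and low frequencies decay by two-particle mixing. For independent random diffeomorphisms, a pseudodifferential argument of this kind is due to DeWitt and Dolgopyat [11]. We adapt it to a Markovian, unbounded velocity.

#### 1.3.2. Discrete monotonicity for the active scalar

Suppose that $\theta_0$ is bounded and small in $H^{-s}$. Over a fixed time, the true flow map then differs from the passive one by an area-preserving map that is $C^1$-close to the identity. This map depends on the noise and on $\theta_0$ in a way we cannot describe. However, *every* such map changes the $H^{-s}$ norm by a factor close to one. The contraction therefore survives the feedback.

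#### 1.3.3. Irreducibility and transfer

Two strong shears, generated through the forced modes, make any temperature weakly small. They act too quickly for buoyancy to respond. Theorem A then gives (1.2). We deduce (1.3) by splitting time into a long interval for attraction and a short one for mixing, as in [22, Section 2.2.3].

### 1.4. Organization of the paper

Section 2 proves Theorem A. Section 3 collects energy and stability estimates. Section 4 establishes the contraction of negative Sobolev norms, and Section 5 solves the control problem. Section 6 proves Theorem B and Corollary 1.1.

Constants may depend on $\nu$ and on the noise, but never on $\kappa$.

## 2. Attraction criterion for Markov chains

**Proof of Theorem A.** Extend $n(z)$ by setting $n(z)=2$ when $F(z)>\delta$. Put
$$\varepsilon=\frac p{4K},\qquad R=\frac{2K}{1-a},\qquad G=\min\{1,F/\delta\},\qquad \Psi=\sqrt{G\,(1+\varepsilon\mathcal E)} .$$

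*Step 1 (One step).* By the Cauchy–Schwarz inequality and (a),
$$\big(\mathbb E_z\Psi(z_{n(z)})\big)^2\le\mathbb E_zG(z_{n(z)})\,\big(1+\varepsilon a\mathcal E(z)+\varepsilon K\big).$$
The right side is at most $\Psi(z)^2$ times the following factor:

- $\frac12(1+\frac p4)$ if $F(z)\le\delta$, by (b);
- $(1-\frac p2)(1+\frac p4)$ if $F(z)>\delta$ and $\mathcal E(z)\le R$, by (c);
- $\big(1+\varepsilon\frac{1+a}2R\big)/(1+\varepsilon R)$ if $F(z)>\delta$ and $\mathcal E(z)>R$, since then $a\mathcal E+K\le\frac{1+a}2\mathcal E$.

All three factors are less than one. Hence $\mathbb E_z\Psi(z_{n(z)})\le\varrho\Psi(z)$ for some $\varrho<1$.

*Step 2 (Iteration).* Define stopping times by $\tau_0=0$ and $\tau_{j+1}=\tau_j+n(z_{\tau_j})$. Since $\min\{1,F\}\le\Psi$, the strong Markov property gives
$$\mathbb E_z\min\{1,F(z_{\tau_j})\}\le\varrho^j\Psi(z).$$

Every integer $n$ lies in some interval $[\tau_j,\tau_j+T)$, and then $j\ge n/T-1$. By (a) and Jensen's inequality, $\mathbb E_z\min\{1,F(z_i)\}\le K^i\min\{1,F(z)\}$. Therefore
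$$\mathbb E_z\min\{1,F(z_n)\}\le K^T\sum_{j\ge n/T-1}\varrho^j\Psi(z).\qquad\square$$

## 3. Energy profiles and stability

We also consider (1.1) for an arbitrary continuous path $W$, with $W(0)=0$ and values in $\mathbf H_0=\operatorname{span}\{e_k:k\in\mathcal Z\}$. All norms on $\mathbf H_0$ are equivalent, and we denote one of them by $|\cdot|$.

For data in $\mathcal X_M$ there is a unique global solution, with
$$u\in C(\mathbb R_+;\mathbf H^1)\cap L^2_{\rm loc}(\mathbb R_+;H^2),\qquad\theta_t\in\mathcal B_M .$$
This follows from the estimates below by the standard approximation arguments used for $W=0$ in [6, 17]. For Brownian $W$, the solutions form a Markov process. We set
$$\ell(t_0,t)=\int_{t_0}^t\|u_r\|_{C^{5/4}}\,dr,$$
where the Hölder norm is normalized to dominate $\|\nabla u\|_{L^\infty}$. Matrices carry the operator norm.

### 3.1. The transport equation

**Lemma 3.1.** (1) *If $\psi$ is an area-preserving $C^1$ diffeomorphism and $0\le s\le1$, then*
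$$\|f\circ\psi^{-1}\|_{-s}\le\|D\psi\|_{L^\infty}^s\|f\|_{-s}.$$

(2) *Let $v,v'$ be divergence-free fields with $\int_0^T(\|v\|_{C^{5/4}}+\|v'\|_{C^{5/4}})\,dt\le L$. Let $h$ be a continuous path in $\mathbb R^2$ with $h(0)=0$. Let $\Phi$ be the flow of $v$, and let*
$$X_t(x)=x+\int_0^tv'(r,X_r(x))\,dr+h(t).$$
*Put $\epsilon=\int_0^T\|v-v'\|_{C^1}dt+\sup_{[0,T]}|h|$. Then*
$$\|DX_T-D\Phi_T\|_{L^\infty}\le C_L\min\{1,\epsilon^{1/4}\}.$$
*Moreover, the derivatives of $X_T\circ\Phi_T^{-1}$ and of its inverse are bounded by $1+C_L\min\{1,\epsilon^{1/4}\}$.*

**Proof.** (1) The map $g\mapsto g\circ\psi$ preserves zero means. It is an isometry of $L^2$ and has norm at most $\|D\psi\|_{L^\infty}$ on $H^1$. Interpolate, and use $\langle f\circ\psi^{-1},g\rangle=\langle f,g\circ\psi\rangle$.

(2) The matrices $DX_t$, $D\Phi_t$ and their inverses are bounded by $e^L$. Gronwall's inequality gives $|X_t-\Phi_t|\le C_L\epsilon$. Hence the coefficients of the two linearized equations differ by at most
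$$\|v-v'\|_{C^1}+\|v\|_{C^{5/4}}(C_L\epsilon)^{1/4}.$$
A second use of Gronwall's inequality and the chain rule give the claims. $\square$

Take $v'=u$ and $h=\sqrt{2\kappa}\,\tilde\beta$, where $\tilde\beta$ is an auxiliary planar Brownian motion with expectation $\tilde{\mathbb E}$. The Feynman–Kac formula reads
$$\theta_t=\tilde{\mathbb E}\,[\theta_0\circ X_t^{-1}].\tag{3.1}$$
Thus, for all $\kappa\ge0$ and $0\le s\le1$,
$$\|\theta_t\|_{-s}\le e^{s\ell(t_0,t)}\|\theta_{t_0}\|_{-s}.\tag{3.2}$$

### 3.2. The coupled system

**Lemma 3.2.** *Let $\theta_0\in\mathcal B_M$.*

1. *If $\|w_0\|\le R$ and $\sup_{[0,T]}|W|\le A$, then $\sup_{[0,T]}\|w_t\|+\ell(0,T)\le C(T,A,R,M)$.*
2. *If $\|u_0\|\le1$ and $\sup_{[0,1]}|W|\le1$, then $\|w_1\|\le C_M$.*

**Proof.** The vorticity satisfies
$$\partial_tw=\nu\Delta w-\operatorname{div}(uw)+\partial_1\theta+\partial_t\operatorname{curl}W.$$
For $0<t\le1$, the heat semigroup obeys
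$$\|e^{\nu t\Delta}f\|_{C^{1/4}}\le Ct^{-5/8}\|f\|,\qquad\|e^{\nu t\Delta}\operatorname{div}f\|_{C^{1/4}}\le Ct^{-7/8}\|f\|_{L^4}.$$
Also $\|uw\|_{L^4}\le C\|\nabla w\|^2$ and $\|u\|_{C^{5/4}}\le C\|w\|_{C^{1/4}}$. Integrating Duhamel's formula in time gives
$$\ell(0,1)\le C\Big(M+\|w_0\|+\int_0^1\|\nabla w\|^2dt+\sup_{[0,1]}|W|\Big).\tag{3.3}$$

Next, both $y=u-W$ and $y=w-\operatorname{curl}W$ satisfy the energy inequality
$$\tfrac d{dt}\|y\|^2+\nu\|\nabla y\|^2\le C(A,M)(1+\|y\|^2).$$
The inequality for the vorticity, with (3.3), proves (1). For (2), the inequality for the velocity gives a time $t_0\le1$ with $\|w_{t_0}\|\le C_M$. We then apply the vorticity inequality from $t_0$. $\square$

**Lemma 3.3.** *There are $a\in(e^{-\nu},1)$, $b>0$ and $s_0\in(0,\frac12]$, independent of $M$, with the following property. Put $\mathcal E(u)=b\|w\|^2$. For every $M\ge0$ there is $K_M$ such that, for data in $\mathcal X_M$, $0<s\le s_0$, $t\ge0$ and $n\in\mathbb N$,*
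$$\mathbb E\,e^{s\mathcal E(u_t)}\le\exp\big(s[e^{-\nu t}\mathcal E(u_0)+K_M]\big),\tag{3.4}$$
$$\mathbb E\,e^{s[\mathcal E(u_1)+2\ell(0,1)]}\le\exp\big(s[a\mathcal E(u_0)+K_M]\big),\tag{3.5}$$
$$\mathbb E\,e^{s[\mathcal E(u_n)+2\ell(0,n)]}\le\exp\big(s[\mathcal E(u_0)+nK_M]\big).\tag{3.6}$$

**Proof.** We have $2|\langle\theta,\partial_1w\rangle|\le\frac\nu2\|\nabla w\|^2+C_M$. Itô's formula therefore gives
$$d\|w\|^2+\tfrac32\nu\|\nabla w\|^2dt\le C_M\,dt+dm,$$
where $m$ is a local martingale with $d\langle m\rangle\le C\|w\|^2dt$, and $C$ does not depend on $M$.

Apply the exponential supermartingale inequality to $m$ and to $\int_0^\cdot e^{-\nu(t-r)}dm_r$. For some $\eta_0\in(0,1]$ independent of $M$, we obtain
$$\mathbb E\,e^{\eta_0\|w_t\|^2}\le C_Me^{\eta_0e^{-\nu t}\|w_0\|^2},\qquad\mathbb E\,e^{\eta_0\nu\int_0^1\|\nabla w\|^2dt}\le C_Me^{\eta_0\|w_0\|^2}.$$
By (3.3) and the Gaussian tails of $W$, there is $\eta_1>0$, independent of $M$, such that
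$$\mathbb E\,e^{\eta_1\ell(0,1)}\le C_Me^{\|w_0\|^2}.$$

Take $a=(1+e^{-\nu})/2$, and define $b$ by $be^{-\nu}+2/\eta_1=ab$. Choose $s_0\le\frac12$ with $s_0(b/\eta_0+2/\eta_1)\le1$. Hölder's inequality gives (3.4) and (3.5). Iterating (3.5) gives (3.6). $\square$

Let $\mathsf P$ be the Leray projection and $B(u,v)=\mathsf P(u\cdot\nabla v)$. The constant in the next lemma depends on only one of the two solutions. This will matter in Section 5.

**Lemma 3.4.** *Let $z=(u,\theta)$ solve* (1.1) *with diffusivity $0$ and path $W$, and suppose $\sup_{[0,T]}\|u\|+\ell(0,T)\le L$. Let $z'=(u',\theta')$ solve* (1.1) *with diffusivity $\kappa\ge0$ and path $W'$, where $\sup_{[0,T]}|W-W'|\le1$. If $z_0,z_0'\in\mathcal X_M$, then*
$$\sup_{[0,T]}d(z_t,z'_t)\le C(T,L,M)\Big(d(z_0,z_0')+\sup_{[0,T]}|W-W'|+\sqrt\kappa\Big).$$

**Proof.** Put $\zeta=W'-W$, $y=u'-u-\zeta$ and $\vartheta=\theta'-\theta$. Then
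$$\partial_ty+B(u',y+\zeta)+B(y+\zeta,u)=\nu\Delta(y+\zeta)+\mathsf P(\vartheta\mathbf g).$$
Test with $y$, and write $u'=u+y+\zeta$ in the term $B(u',\zeta)$. This gives
$$\tfrac d{dt}\|y\|^2\le C(1+\|\nabla u\|_{L^\infty})(\|y\|^2+|\zeta|^2)+C\|\vartheta\|_{-1}^2 .$$

The difference of the temperatures satisfies
$$\partial_t\vartheta+u\cdot\nabla\vartheta=-\operatorname{div}((y+\zeta)\theta')+\kappa\Delta\theta'.$$
Since $2\kappa\int_0^T\|\nabla\theta'\|^2dt\le\|\theta'_0\|^2$, Duhamel's formula and Lemma 3.1(1) yield
$$\|\vartheta_t\|_{-1}\le e^L\Big(\|\vartheta_0\|_{-1}+M\int_0^t\|y+\zeta\|\,dr+\sqrt{\kappa T}\,\|\theta_0'\|\Big).$$
Gronwall's inequality completes the proof. $\square$

## 4. Contraction of negative Sobolev norms

### 4.1. Results and outline of proof

Let $\bar u$ be the Navier–Stokes solution with datum $u_0$, let $\Phi_t$ be its flow, and put $U_tf=f\circ\Phi_t^{-1}$. Section 3 applies to $\bar u$ with $M=0$, and we write $\bar\ell$ for the corresponding integral $\ell$.

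We use the standard smoothing estimate [19, Chapter 2]: for each $n$ there are $C,m$ with
$$\mathbb E\|\bar u_1\|_{H^n}^2\le C(1+\|w_0\|)^m.\tag{4.1}$$
We also use the following known results.

**Theorem 4.1** (Hairer–Mattingly [15]; Cooperman–Rowan [10]). *Assume* (S).

1. [15] *For every small $\eta>0$ there are $C,\gamma_0>0$ with*
$$\|\mathscr D(\bar u_t)-\mu\|_L^*\le Ce^{\eta\|w_0\|^2-\gamma_0t}.$$
2. [10] *The projective process, consisting of $\bar u_t$, $\Phi_t(x)$ and the direction of $D\Phi_t(x)v$, has a unique stationary measure $\hat\mu$. The top Lyapunov exponent $\lambda=\int v\cdot(\nabla u(x)v)\,d\hat\mu$, where $|v|=1$, is positive.*
3. [10] *There are $n_0,m_0,\gamma_0>0$ with the following property. For every $R$ and every smooth $e$ with zero mean there is $C$ such that*
$$\big|\mathbb E\,e(\Phi_t(x))\,e(\Phi_t(y))\big|\le C|x-y|^{-m_0}e^{-\gamma_0t}$$
*for all $x\ne y$, $t\in\mathbb N$ and $\|u_0\|_{H^{n_0}}\le R$.*

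Part (3) is the consequence of the exponential mixing of the two-point process that we need. For noise acting on all high modes, parts (2) and (3) go back to [3, 4].

The results of this section are the next two propositions.

**Proposition 4.2** (Passive scalar). *There are $s\in(0,s_0/2]$ and $\gamma>0$ such that, for every $R$,*
$$\mathbb E\|U_tf\|_{-s}^2\le C_Re^{-\gamma t}\|f\|_{-s}^2\qquad\text{for }f\in L^2,\ \|w_0\|\le R,\ t\in\mathbb N .$$

With this value of $s$, define
$$F(u,\theta)=e^{s\mathcal E(u)/2}\,\|\theta\|_{-s}.\tag{4.2}$$

**Proposition 4.3** (Active scalar). *For every $M$ there are $\delta\in(0,1)$, $\kappa_0>0$ and $T\ge2$ such that* (H)(b) *holds on $\mathcal X_M$ for all $\kappa\in[0,\kappa_0]$.*

We treat high frequencies in Section 4.2 and low frequencies in Section 4.3. Section 4.4 combines them, and Section 4.5 adds the buoyancy.

### 4.2. High-frequency dissipation

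**Lemma 4.4.** *As $T\to\infty$, one has $T^{-1}\mathbb E\log|D\Phi_T(x)v|\to\lambda$, uniformly for $\|w_0\|\le R$, $x\in\mathbb T^2$ and $|v|=1$.*

**Proof.** Along the projective process $(\bar u_t,x_t,v_t)$,
$$\log|D\Phi_T(x)v|=\int_0^Tv_t\cdot(\nabla\bar u_t(x_t)v_t)\,dt .$$
By (3.5), the interval $[0,1]$ contributes a bounded amount to the expectation.

Take any sequence of admissible initial points and any times $T_j\to\infty$. By (3.4) and (4.1), the second moments of $\|\bar u_t\|_{H^n}$ are bounded for $t\ge1$, for every $n$. So the averages of the laws over $[1,T_j]$ are tight, with the $H^n$ topology on the velocity. By the Feller property every limit point is stationary, and hence equals $\hat\mu$. The integrand is continuous and bounded by $C\|\bar u_t\|_{H^3}$, so it is uniformly integrable. The claim follows. $\square$

Fix $R_0$ with $(1-a)bR_0^2\ge K_0+2$, where $K_0$ is the constant of Lemma 3.3 for $M=0$. Let $\Pi_J$ be the projection onto frequencies at most $J$.

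**Lemma 4.5.** *There are an integer $T_0$ and $s_1\in(0,s_0/2]$ with the following property. Put $n=1$ if $\|w_0\|>R_0$, and $n=T_0$ otherwise. For every $s\in(0,s_1]$ there are $J,C$ such that, for all $u_0$ and $f\in L^2$,*
$$\mathbb E\big[e^{s\mathcal E(\bar u_n)}\|U_nf\|_{-s}^2\big]\le(1-s)e^{s\mathcal E(u_0)}\|f\|_{-s}^2+C\|\Pi_Jf\|^2 .\tag{4.3}$$

**Proof.** If $\|w_0\|>R_0$, then (3.2) and (3.5) bound the left side by $e^{-2s}e^{s\mathcal E(u_0)}\|f\|^2_{-s}$. This suffices, since $s\le\frac12$. From now on let $\|w_0\|\le R_0$.

*Step 1 (The averaged symbol).* For a unit vector $v$, put
$$Y=\mathcal E(\bar u_{T_0})-2\log|D\Phi_{T_0}(x)v| .$$
By (3.4), $\mathbb E\,\mathcal E(\bar u_{T_0})$ is bounded independently of $T_0$. Lemma 4.4 therefore lets us fix $T_0$ so that $\mathbb EY\le-3$ for all $u_0,x,v$.

Moreover, $|Y|\le\mathcal E(\bar u_{T_0})+2\bar\ell(0,T_0)$, which has a uniformly bounded exponential moment by (3.6). Hence, for $s\le s_1$ with $s_1$ small,
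$$\mathbb E\,e^{sY}\le1-3s+Cs^2\le1-2s .\tag{4.4}$$

*Step 2 (Truncation and smoothing).* Fix such an $s$, and let $\Omega_A=\{\sup_{[0,T_0]}|W|\le A\}$. By (3.2), (3.6) with $2s$, and the Cauchy–Schwarz inequality, we can fix $A$ so that $\Omega_A^c$ contributes at most $\frac s4\|f\|_{-s}^2$ to (4.3).

Let $\Phi^\varepsilon$ be the time-$T_0$ flow of a spatial mollification of $\bar u$ at scale $\varepsilon$. Put $U^\varepsilon f=f\circ(\Phi^\varepsilon)^{-1}$. On $\Omega_A$, Lemmas 3.1 and 3.2 give
$$\|U_{T_0}f\|_{-s}\le(1+o(1))\|U^\varepsilon f\|_{-s},\qquad|D\Phi^\varepsilon(x)v|\ge(1-o(1))|D\Phi_{T_0}(x)v| .$$
Here $o(1)$ tends to zero with $\varepsilon$, uniformly in $u_0,f,x,v$ and the noise. For fixed $\varepsilon$, the maps $\Phi^\varepsilon$ and their inverses range over a bounded subset of $C^\infty$.

*Step 3 (Gårding's inequality).* We use the change of variables formula and the sharp Gårding inequality for pseudodifferential operators [23, Section 18.1].

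The operator $(U^\varepsilon)^*\Lambda^{-2s}U^\varepsilon$ is classical, of order $-2s$. Its principal symbol is
$$|D\Phi^\varepsilon(x)^{-\top}\xi|^{-2s}=|D\Phi^\varepsilon(x)\xi^\perp|^{-2s},$$
where the equality holds because the matrix is $2\times2$ with determinant one. On $\Omega_A$, its symbol seminorms are uniformly bounded.

It follows that
$$\mathcal A=\mathbb E\big[\mathbf 1_{\Omega_A}e^{s\mathcal E(\bar u_{T_0})}(U^\varepsilon)^*\Lambda^{-2s}U^\varepsilon\big]$$
is an operator of the same class, with seminorms bounded uniformly in $u_0$. By (4.4), its principal symbol is at most $(1-2s+o(1))|\xi|^{-2s}$. Gårding's inequality gives
$$\langle\mathcal Af,f\rangle\le(1-2s+o(1))\|f\|_{-s}^2+C_\varepsilon\|f\|_{-s-1/2}^2 .$$
Finally, $\|f\|^2_{-s-1/2}\le J^{-1}\|f\|_{-s}^2+\|\Pi_Jf\|^2$. Taking first $\varepsilon$ small and then $J$ large proves (4.3). $\square$

### 4.3. Low-frequency decay

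**Lemma 4.6.** *There are $s_2,\gamma_1>0$ such that, for all $s\in(0,s_2]$, $R$ and $J$,*
$$\mathbb E\|\Pi_JU_tf\|^2\le C(R,J)e^{-\gamma_1t}\|f\|_{-s}^2\qquad\text{for }f\in L^2,\ \|w_0\|\le R,\ t\in\mathbb N .$$

**Proof.** It suffices to estimate $\mathbb E\langle U_tf,e\rangle^2$ for one real Fourier mode $e$, with a rate independent of $e$ and $R$. We have
$$\mathbb E\langle U_tf,e\rangle^2=\iint f(x)f(y)\,\mathcal K_t(x,y)\,dx\,dy,\qquad\mathcal K_t(x,y)=\mathbb E\,e(\Phi_t(x))e(\Phi_t(y)).$$

*Step 1 (Smooth velocity).* If $u_0$ lies in a bounded subset of $H^{n_0}$, Theorem 4.1(3) gives
$$|\mathcal K_t|\le C\min\{1,|x-y|^{-m_0}e^{-\gamma_0t}\}.$$
So the $L^2$ norm of $\mathcal K_t$ decays exponentially, and
$$\mathbb E\langle U_tf,e\rangle^2\le Ce^{-ct}\|f\|^2 .\tag{4.5}$$

*Step 2 (General velocity).* Put $V(u)=e^{s_0\mathcal E(u)}+\|u\|_{H^{n_0}}$. By (3.4) and (4.1),
$$\mathbb EV(\bar u_1)\le Ce^{as_0\mathcal E(u_0)}\le\tfrac12V(u_0)+C_1 .$$
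Hence the time $\sigma=\min\{j\ge1:V(\bar u_j)\le4C_1\}$ satisfies $\mathbb P(\sigma>j)\le C_R(3/4)^j$.

On $\{\sigma\le t/2\}$, apply the strong Markov property and Step 1 to $U_\sigma f$, which has the same $L^2$ norm as $f$. On the complement, use $|\langle U_tf,e\rangle|\le\|e\|\|f\|$. This proves (4.5) for $\|w_0\|\le R$, with a smaller $c$ that is independent of $R$ and $e$.

*Step 3 (Interpolation).* By (3.2) and (3.6),
$$\mathbb E\langle U_tf,e\rangle^2\le Ce^{s_0K_0t}\|f\|_{-s_0}^2 .$$
Interpolate the linear map $f\mapsto\langle U_tf,e\rangle\in L^2(\Omega)$ between this bound and (4.5). We obtain the bound
$$C\exp\big(-(1-s/s_0)ct+sK_0t\big)\|f\|_{-s}^2 ,$$
whose rate is at least $c/2$ when $s$ is small. $\square$

### 4.4. Proof of Proposition 4.2

Take $s=\min\{s_1,s_2\}$. Let $\tau_0=0$, and let $\tau_{j+1}-\tau_j\in\{1,T_0\}$ be the step that Lemma 4.5 assigns to $\bar u_{\tau_j}$. Put
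$$a_j=\mathbb E\big[e^{s\mathcal E(\bar u_{\tau_j})}\|U_{\tau_j}f\|_{-s}^2\big].$$
The time $\tau_j$ is an integer with $\tau_j\ge j$. The strong Markov property and Lemmas 4.5 and 4.6 therefore give
$$a_{j+1}\le(1-s)a_j+C\sum_{t\ge j}\mathbb E\|\Pi_JU_tf\|^2\le(1-s)a_j+C_Re^{-\gamma_1j}\|f\|_{-s}^2 .$$
Hence $a_j\le C_Re^{-cj}\|f\|_{-s}^2$, with $c>0$ independent of $R$.

Every integer $t$ lies in some interval $[\tau_j,\tau_j+T_0)$, with $j\ge t/T_0-1$. By (3.2) and (3.6),
$$\mathbb E\|U_tf\|_{-s}^2\le e^{sK_0T_0}\sum_{j\ge t/T_0-1}a_j .\qquad\square$$

### 4.5. Proof of Proposition 4.3

By (3.2), and by (3.5) with $s/2$ in place of $s$,
$$\mathbb EF(z_1)\le\exp\big(\tfrac s2[K_M-(1-a)\mathcal E(u_0)]\big)F(z_0).\tag{4.6}$$
Choose $R$ so that this factor is at most $\frac12$ when $\|w_0\|>R$. For such states we take $n(z_0)=1$.

Now let $\|w_0\|\le R$. By the Cauchy–Schwarz inequality and (3.4),
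$$\mathbb EF(z_T)\le C_*\big(\mathbb E\|\theta_T\|_{-s}^2\big)^{1/2},\tag{4.7}$$
where $C_*$ depends on $R$ and $M$ but not on $T$. Put $\varepsilon=1/(20C_*^2)$. By Proposition 4.2, fix $T\ge2$ such that
$$\mathbb E\|U_T\theta_0\|_{-s}^2\le\varepsilon\|\theta_0\|_{-s}^2 .$$
Let $\Omega_A=\{\sup_{[0,T]}|W|\le A\}$. By (3.2), (3.6) and the Cauchy–Schwarz inequality, fix $A$ such that
$$\mathbb E\big[\mathbf 1_{\Omega_A^c}\|\theta_T\|_{-s}^2\big]\le\varepsilon\|\theta_0\|_{-s}^2 .$$

On $\Omega_A$ we compare $(u,\theta)$ with the solution $(\bar u,0)$ that has the same initial velocity and the same noise. By Lemma 3.2, both velocities are bounded in $L^1(0,T;C^{5/4})$ by a deterministic constant. If $F(z_0)\le\delta$, then $\|\theta_0\|_{-1}\le\delta$, and Lemma 3.4 gives
$$\sup_{[0,T]}\|u-\bar u\|\le C(\delta+\sqrt\kappa).$$
By interpolation, $\int_0^T\|u-\bar u\|_{C^1}dt$ tends to zero with $\delta$ and $\kappa$. The convergence is uniform in the data and on $\Omega_A$.

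Let $X$ be the flow in (3.1), and put $\psi=X_T\circ\Phi_T^{-1}$. Then
$$\theta_T=\tilde{\mathbb E}\big[(U_T\theta_0)\circ\psi^{-1}\big].$$
Lemma 3.1 shows that, for $\delta$ and $\kappa_0$ small enough, on $\Omega_A$ we have
$$\|\theta_T\|_{-s}\le\tilde{\mathbb E}\|D\psi\|_{L^\infty}^s\,\|U_T\theta_0\|_{-s}\le2\|U_T\theta_0\|_{-s}.$$
This estimate is pathwise, so the dependence of $\psi$ on the noise and on $\theta_0$ plays no role.

Altogether, $\mathbb E\|\theta_T\|_{-s}^2\le5\varepsilon\|\theta_0\|_{-s}^2$. By (4.7),
$$\mathbb EF(z_T)\le\tfrac12\|\theta_0\|_{-s}\le\tfrac12F(z_0).$$
We take $n(z_0)=T$. $\square$

## 5. Analysis of the controlled system

In this section $\kappa=0$, the temperature lies in $\mathcal B_M$, and $W$ is a deterministic continuous path in $\mathbf H_0$.

Write $z\rightsquigarrow z'$ if, for every $\varepsilon>0$, some path steers $z$ to within distance $\varepsilon$ of $z'$ in time at most $\varepsilon$.

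**Proposition 5.1.** *Every $z\in\mathcal X_M$ satisfies $z\rightsquigarrow(0,0)$.*

Steps 1 and 2 below follow the saturation method of Agrachev and Sarychev [1], in the scaling form of Glatt-Holtz, Herzog and Mattingly [13]. We need to check that the temperature does not move during these steps.

**Proof.** We repeatedly use the following rule.

> Suppose $z\rightsquigarrow y_j$, the unforced solution goes from $y_j$ to $y_j'$ in time $t_j$, and $y_j'\rightsquigarrow y_j''$. If $t_j\to0$ and $y_j''\to z'$, then $z\rightsquigarrow z'$.

To prove it, fix a large $j$, choose the last control first, and use Lemma 3.4 to decide how accurate the earlier one must be. In particular, $\rightsquigarrow$ is transitive and closed in its second argument. We also note that
$$\|\theta_t-\theta_0\|_{-1}\le M\int_0^t\|u\|\,dr.\tag{5.1}$$

Let $\mathcal D$ be the set of divergence-free trigonometric polynomials $\zeta$ such that $(u,\theta)\rightsquigarrow(u+c\zeta,\theta)$ for all $c\in\mathbb R$ and all $(u,\theta)\in\mathcal X_M$. It is a vector space.

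*Step 1 (Forced modes).* For $\zeta\in\mathbf H_0$, take $W(t)=t\zeta/\tau$ on $[0,\tau]$. By Lemma 3.2, $u$ is bounded in $H^1$ uniformly in $\tau\le1$. Hence $\partial_t(u-W)$ is bounded in $H^{-1}$. By interpolation, $\|u_\tau-\zeta-u_0\|\le C\tau^{1/2}$. Together with (5.1), this shows that $\mathbf H_0\subset\mathcal D$.

*Step 2 (All modes).* Let $\zeta\in\mathcal D$, $c>0$ and $N\ge1$. Consider the unforced solution with data $(u_0+N\zeta,\theta_0)$ on $[0,c/N^2]$. Write
$$u=N\zeta+y+r,\qquad y(t)=u_0-N^2tB(\zeta,\zeta).$$
Then $y$ is bounded in $H^1$, $r(0)=0$, and
$$\partial_tr+NB(\zeta,y+r)+NB(y+r,\zeta)+B(y+r,y+r)=\nu\Delta(N\zeta+y+r)+\mathsf P(\theta\mathbf g).$$
Test with $r$. By Ladyzhenskaya's inequality,
$$|\langle B(y+r,y+r),r\rangle|=|\langle B(y+r,y),r\rangle|\le\tfrac\nu4\|\nabla r\|^2+C(1+\|r\|^2).$$
The remaining terms are estimated directly, and we obtain
$$\tfrac d{dt}\|r\|^2\le CN(1+\|r\|^2).\tag{5.2}$$
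Thus $\|r\|^2\le C/N$. By (5.1), the temperature moves by $O(1/N)$ in $H^{-1}$. We now subtract $N\zeta$ from the velocity and let $N\to\infty$. The rule gives
$$(u_0,\theta_0)\rightsquigarrow(u_0-cB(\zeta,\zeta),\theta_0).$$

Suppose $e_k,e_l\in\mathcal D$, and take $\zeta=e_k\pm e_l$. Since $B(e_k,e_k)=B(e_l,e_l)=0$, we find that $B(e_k,e_l)+B(e_l,e_k)\in\mathcal D$.

If $k,l$ are not parallel and $|k|\ne|l|$, these expressions, taken over the signs of $k$ and $l$, span the modes with wave vectors $\pm k\pm l$. Under (S), iteration produces every nonzero wave vector [14, Section 4]. By density,
$$(u,\theta)\rightsquigarrow(u',\theta)\qquad\text{for all }u,u'\in\mathbf H^1 .\tag{5.3}$$

*Step 3 (Two shears).* Let $\zeta=(0,\sin x_1)$, whose flow is $S_A(x)=(x_1,x_2+A\sin x_1)$. Consider the unforced solution with data $(N\zeta,\theta_0)$ on $[0,A/N]$.

Since $B(\zeta,\zeta)=0$, inequality (5.2) holds for $r=u-N\zeta$. It gives $\|r\|\le C_A$, uniformly in $N$. Compare $\theta$ with the scalar transported by $N\zeta$, as in the proof of Lemma 3.4. We get
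$$\|\theta_{A/N}-\theta_0\circ S_A^{-1}\|_{-1}\le e^AM\int_0^{A/N}\|r\|\,dt\le\frac{C_A}N .$$
Using (5.3) before and after this shear, we conclude that $(u_0,\theta_0)\rightsquigarrow(0,\theta_0\circ S_A^{-1})$.

Composition with $S_A$ multiplies $e^{ik\cdot x}$ by $e^{iAk_2\sin x_1}$. If $k_2\ne0$, this factor tends weakly to zero as $A\to\infty$. Hence $\theta_0\circ S_A^{-1}$ converges weakly in $L^2$, and so strongly in $H^{-1}$, to the average $\theta^*(x_1)$ of $\theta_0$ over $x_2$. Therefore $(u_0,\theta_0)\rightsquigarrow(0,\theta^*)$.

The same argument with the shear $(\sin x_2,0)$ replaces $\theta^*$ by its average over $x_1$, which is zero. $\square$

## 6. Exponential mixing for the random Boussinesq equations

Fix $M$. We apply Theorem A to the chain $z_n=(u_n,\theta_n)$ on $\mathcal X_M$, with $\mathcal E$ from Lemma 3.3 and $F$ from (4.2).

Hypothesis (a) follows from (3.4), Jensen's inequality and (4.6). Hypothesis (b) is Proposition 4.3. It remains to verify (c).

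### 6.1. Irreducibility

The set $\mathcal C=\{z\in\mathcal X_M:\mathcal E(u)\le2K/(1-a)\}$ is compact for the metric $d$. Let $\varepsilon\in(0,1)$.

For $z\in\mathcal C$, Proposition 5.1 gives a path that brings $z$ as close to $(0,0)$ as we wish, in time less than one. Extend this path by a constant. Since $(0,0)$ is an equilibrium, Lemma 3.4 shows that we can arrange $d(z_1,0)<\varepsilon/2$.

By Lemma 3.4 again, $d(z_1,0)<\varepsilon$ remains true for nearby initial states, uniformly nearby paths, and small $\kappa$. Cover $\mathcal C$ by finitely many of these neighbourhoods. The Wiener measure has full support, so there are $p_1,\kappa_1>0$ with
$$\mathbb P_z\big(d(z_1,0)<\varepsilon\big)\ge p_1\qquad\text{for }z\in\mathcal C,\ \kappa\le\kappa_1 .$$

Independently, the event $\sup_{[1,2]}|W-W(1)|\le\varepsilon$ has positive probability. On the intersection of the two events, Lemma 3.2(2) gives $\|w_2\|\le C_M$. Lemma 3.4, applied with the zero solution, gives $\|\theta_2\|_{-1}\le C_M(\varepsilon+\sqrt\kappa)$. Since $\|\theta\|_{-s}\le\|\theta\|_{-1}^s\|\theta\|^{1-s}$, we obtain
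$$F(z_2)\le C_M(\varepsilon+\sqrt\kappa)^s .$$
Choose $\varepsilon$, and then $\kappa_*\in(0,\min\{\kappa_0,\kappa_1\}]$, so that this is at most $\delta/2$ for $\kappa\le\kappa_*$. Then (c) holds uniformly for $\kappa\in[0,\kappa_*]$.

### 6.2. Exponential attraction

Let $\kappa\le\kappa_*$. By (3.2),
$$\sup_{[n,n+1]}\|\theta_r\|_{-1}\le\min\big\{C_M,\ e^{s\ell(n,n+1)}\|\theta_n\|_{-s}\big\}.$$
By (3.5) with $s/2$, the conditional expectation of the right side given $z_n$ is at most $C\min\{1,F(z_n)\}$. We apply Theorem A and sum over $n\ge\lfloor t\rfloor$. This proves (1.2).

For $\kappa>\kappa_*$, estimate (1.2) follows from $\|\theta_t\|\le e^{-\kappa_*t}\|\theta_0\|$.

### 6.3. Extending mixing to the whole space

If $\|w_0\|\ge e^{\nu t/4}$ or $t$ is bounded, then (1.3) is trivial for $\gamma\le\nu/4$ and $C$ large. Assume otherwise. Let $\gamma$ be the rate in (1.2), and write $t=j+k$, with $k=\lceil\varepsilon t\rceil$, $\varepsilon$ small and $j\ge t/2$. By (3.4),
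$$\mathbb E\,e^{s_0\mathcal E(u_j)}\le C .\tag{6.1}$$

Let $\bar u$ now be the Navier–Stokes solution that starts from $u_j$ at time $j$, with the same noise. The energy estimate gives
$$\tfrac d{dr}\|u-\bar u\|^2\le2\|\nabla\bar u\|_{L^\infty}\|u-\bar u\|^2+C\|\theta\|_{-1}^2 .$$
Consequently,
$$\|u_t-\bar u_t\|\le C\sqrt k\;e^{\bar\ell(j,t)}\sup_{r\ge j}\|\theta_r\|_{-1}.$$
By (3.6) and (6.1),
$$\mathbb P\big(\bar\ell(j,t)>\gamma j/2\big)\le Ce^{s_0K_0k-s_0\gamma j}.$$
Combining these bounds with (1.2), we get
$$\mathbb E\min\{1,d(z_t,(\bar u_t,0))\}\le C\sqrt k\,(1+\|w_0\|)e^{-\gamma j/2}+Ce^{s_0K_0k-s_0\gamma j}.$$

On the other hand, Theorem 4.1(1), the Markov property and (6.1) give
$$\|\mathscr D(\bar u_t)-\mu\|_L^*\le Ce^{-\gamma_0k}.$$
For $\varepsilon$ small, all three terms decay exponentially in $t$. This proves (1.3), after decreasing $\gamma$.

The measure $\mu\otimes\delta_0$ is stationary. By (1.3), the laws converge to it from every point of $\mathcal X$. Dominated convergence shows that there is no other stationary measure. Theorem B is proved. $\square$

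### 6.4. Proof of Corollary 1.1

Put $D=\sup_{t\ge0}e^{\gamma t/2}\|\theta_t\|_{-1}$. Summing (1.2) over unit intervals bounds $\mathbb ED$ and proves (1).

Let $\kappa=0$. Then
$$\|\theta_0\|^2=\|\theta_t\|^2\le\|\theta_t\|_{-1}\|\nabla\theta_t\|,$$
which gives the lower bound in (2). For the upper bound, $\|\nabla\theta_t\|\le e^{\ell(0,t)}\|\nabla\theta_0\|$. By (3.6) and the Borel–Cantelli lemma, $\limsup_{t\to\infty}\ell(0,t)/t\le K_M/2$ almost surely.

Let $\kappa>0$, and assume $\theta_t\neq0$, since otherwise there is nothing to prove. On $[t-1,t]$,
$$\frac d{dr}\|\theta_r\|^{-2}=2\kappa\,\frac{\|\nabla\theta_r\|^2}{\|\theta_r\|^4}\ge2\kappa\|\theta_r\|_{-1}^{-2}.$$
Integration gives $\|\theta_t\|\le(2\kappa)^{-1/2}\sup_{[t-1,t]}\|\theta_r\|_{-1}$. Together with (1), this proves (3). $\square$

**Remark 6.1.** For scalars advected by white-in-time Gaussian fields, exact exponential decay of a negative Sobolev norm was found by Coti Zelati, Drivas and Gvalani [9]. The point used here is that a contraction in one such norm is stable under arbitrary $C^1$-small area-preserving perturbations. This is what allows the scalar to be active.

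## References

[1] A. Agrachev, A. Sarychev, Navier–Stokes equations: controllability by means of low modes forcing, *J. Math. Fluid Mech.* 7 (2005).

[2] R. Bai, C. Feng, H. Zhao, Exponential mixing for 2D stochastic damped Euler equation driven by bounded noise, arXiv:2606.29352.

[3] J. Bedrossian, A. Blumenthal, S. Punshon-Smith, Lagrangian chaos and scalar advection in stochastic fluid mechanics, *J. Eur. Math. Soc.* 24 (2022).

[4] J. Bedrossian, A. Blumenthal, S. Punshon-Smith, Almost-sure exponential mixing of passive scalars by the stochastic Navier–Stokes equations, *Ann. Probab.* 50 (2022).

[5] J. Bedrossian, A. Blumenthal, S. Punshon-Smith, Almost-sure enhanced dissipation and uniform-in-diffusivity exponential mixing for advection–diffusion by stochastic Navier–Stokes, *Probab. Theory Related Fields* 179 (2021).

[6] D. Chae, Global regularity for the 2D Boussinesq equations with partial viscosity terms, *Adv. Math.* 203 (2006).

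[7] Y. Chen, S. Xiang, Z. Zhang, Exponential mixing for nonlinear Schrödinger equations perturbed by bounded degenerate noise, arXiv:2604.05911.

[8] Y. Chen, S. Xiang, Z. Zhang, J.-C. Zhao, Exponential mixing for Korteweg–de Vries equation with localized noise, arXiv:2608.01863.

[9] M. Coti Zelati, T. Drivas, R. Gvalani, Mixing by statistically self-similar Gaussian random fields, *J. Stat. Phys.* 191 (2024).

[10] W. Cooperman, K. Rowan, Exponential scalar mixing for the 2D Navier–Stokes equations with degenerate stochastic forcing, arXiv:2408.02459.

[11] J. DeWitt, D. Dolgopyat, Conservative coexpanding on average diffeomorphisms, preprint (2025).

[12] J. Földes, N. Glatt-Holtz, G. Richards, E. Thomann, Ergodic and mixing properties of the Boussinesq equations with a degenerate random forcing, *J. Funct. Anal.* 269 (2015).

[13] N. Glatt-Holtz, D. Herzog, J. Mattingly, Scaling and saturation in infinite-dimensional control problems with applications to stochastic partial differential equations, *Ann. PDE* 4 (2018).

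[14] M. Hairer, J. Mattingly, Ergodicity of the 2D Navier–Stokes equations with degenerate stochastic forcing, *Ann. of Math.* 164 (2006).

[15] M. Hairer, J. Mattingly, Spectral gaps in Wasserstein distances and the 2D stochastic Navier–Stokes equations, *Ann. Probab.* 36 (2008).

[16] M. Hairer, J. Mattingly, M. Scheutzow, Asymptotic coupling and a general form of Harris' theorem with applications to stochastic delay equations, *Probab. Theory Related Fields* 149 (2011).

[17] T. Hmidi, S. Keraani, On the global well-posedness of the two-dimensional Boussinesq system with a zero diffusivity, *Adv. Differential Equations* 12 (2007).

[18] A. Kiselev, J. Park, Y. Yao, Small scale formation for the 2-dimensional Boussinesq equation, *Anal. PDE* 17 (2024).

[19] S. Kuksin, A. Shirikyan, *Mathematics of Two-Dimensional Turbulence*, Cambridge University Press, 2012.

[20] I. Kukavica, W. Wang, Long time behavior of solutions to the 2D Boussinesq equations with zero diffusivity, *J. Dynam. Differential Equations* 32 (2020).

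[21] R. Liu, K. Lu, Spectral gap for the three-dimensional damped cubic wave equation with degenerate noise, arXiv:2608.28459.

[22] Z. Liu, D. Wei, S. Xiang, Z. Zhang, J.-C. Zhao, Exponential mixing for random nonlinear wave equations: weak dissipation and localized control, arXiv:2407.15058.

[23] L. Hörmander, *The Analysis of Linear Partial Differential Operators III*, Springer, 1985.
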